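# GIBBS STATES OF THE ISING MODEL WITH A SADDLE-SHAPED INTERFACE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that the interface of an extremal Gibbs state of the nearest-neighbour Ising model need not follow a hyperplane. For every $d\ge 30$ and every sufficiently low temperature, we construct an extremal state on $\mathbb Z^d$ whose interface lies in a thin conical neighbourhood of $\Sigma\times\mathbb R^{d-4}$, where $\Sigma\subset\mathbb R^4$ is the cone over a polyhedral Clifford torus. Thus the analogue of the Bernstein theorem fails for the Ising model in high dimensions. The proof combines an effective submodular energy, discrete calibrations and an induction over scales.

## 1. INTRODUCTION

This paper concerns the possible shapes of interfaces in the Ising model. We begin with the background, in statistical mechanics and in geometry.

**1.1. Interfaces of the Ising model.** Consider spins $\sigma_\xi=\pm1$, $\xi\in\mathbb Z^d$, with formal weight $\exp(\beta\sum_{\xi\sim\xi'}\sigma_\xi\sigma_{\xi'})$. For $d=2$, every Gibbs state is a mixture of the plus and minus states [3, 15]. In any dimension the same holds for translation-invariant states [6].

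For $d\ge3$ and large $\beta$, Dobrushin [12] found extremal states with a flat interface. Jiang and Lang [16] proved that for $d\ge4$ this interface survives at all subcritical temperatures. Rigid diagonal interfaces exist for $d\ge 4$ [18], and Adhikari, Gheissari and Peled [1] constructed rigid tilted states of height functions. In all these examples the interface follows a hyperplane.

The description of all extremal states for $d\ge3$ is an old open problem [13, 9]. For $d=3$, Messager and Miracle-Solé [18] expected interfaces to have no angles or corners. Non-planar ground states are plentiful, orthants for example, but entropy favours rounding their edges. To our knowledge, it has not been known in any dimension whether an extremal state can have a macroscopically non-planar interface.

**1.2. The Bernstein problem.** This is the Ising version of a classical question. Entire area-minimizing boundaries in $\mathbb R^n$ are flat for $n\le7$, while the Simons cone is minimizing in $\mathbb R^8$ [7]. Non-planar phase boundaries also occur for the Allen–Cahn equation [11]. For suitable anisotropic integrands, Morgan [19] showed that the cone over the Clifford torus in $\mathbb R^4$ is minimizing. These constructions use precise knowledge of the integrand, which is not available for the Ising surface tension.

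**1.3. Main results.** For $z=(p,q,r,s)\in\mathbb R^4$ put
$$u=|p+q|,\quad v=|p-q|,\quad x=|r+s|,\quad y=|r-s|,\qquad M=\max(u,x),\quad M^*=\max(v,y).$$
Let $d\ge30$, let $\beta$ be large, and let $z$ denote the first four coordinates. Theorem 6.1 gives an extremal Gibbs state at zero field with the following properties:

- its magnetization is close to $+1$ where $M>(1+e^{-20\beta})M^*+r_0$, with $r_0$ a constant;
- its magnetization is close to $-1$ where $M^*>(1+e^{-20\beta})M+r_0$;
- it is invariant under translations in the last $d-4$ coordinates, and is not stochastically comparable with any other translate of itself.

So its interface follows the cone $\Sigma=\{M=M^*\}$. We have not optimized the bound on $d$, and the result says nothing about low dimensions.

The cone costs no more energy than its competitors, so entropy decides, as in the theory of dominant ground states [8]. Two difficulties arise. A cavity might open at the vertex, and the faces might drift by one lattice layer at each scale.

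Section 2 reduces the problem to inequalities for a set function on a four-dimensional lattice. Section 3 introduces approximating states and calibrations. Sections 4 and 5 deal with the two difficulties, and Section 6 proves the theorem.

## 2. PRELIMINARIES

Put $k=d-4\ge26$ and $\mathbb L=(\mathbb Z+\frac12)^4$, and identify $\mathbb Z^d$ with $\mathbb L\times\mathbb Z^k$. The sets $\{z\}\times\mathbb Z^k$ are *columns*, and bonds inside columns are *vertical*. A bond is *broken* if its spins differ. Constants $C,c$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $d$, and $\beta$ is large in terms of $d$. Distances are graph distances. For $Q\subset\mathbb L$, $\partial Q$ is the set of points of $Q$ with a neighbour outside $Q$, and $\bar Q$ is $Q$ together with its neighbours. Set
$$J=2\beta,\qquad\theta=e^{-2J},\qquad a=\theta^k,\qquad b=\theta^{k+1},\qquad\varepsilon=\theta^{2k-2}.$$

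For $0\le j\le4$ let $w_j=\theta^{k+4-j}$ and $W(j)=w_j-w_0$. Extend $W$ to $j\le8$ with slope $w_4-w_3$, and put $g(j)=Jj/2-W(j)$. For $E\subset\mathbb L$, let $j_z=j_z(E)$ be the number of neighbours of $z$ on the other side of $E$. Define the formal sum
$$G(E)=\sum_z g(j_z(E)).$$
Only its changes under finite modifications are used. Since $g$ is concave and increasing, each term is submodular in $E$.

We allow fields $h:\mathbb L\to[-a,a]$, which multiply the weight by $\exp(\sum h_z\sigma_{z,n})$. Given $E$, put $\bar\sigma_z=1$ on $E$ and $\bar\sigma_z=-1$ elsewhere. Call $(z,n)$ a *minority site* if $\sigma_{z,n}\ne\bar\sigma_z$.

**Definition 2.1.** *A $\mathbb Z^k$-invariant Gibbs state $\mu$ is* admissible with pattern $E$ *if almost surely all clusters of minority sites within each column are finite, and*
$$\mu(\text{all bonds of }\Gamma\text{ are broken})\le e^{-2^{-k}\beta|\Gamma|/k}\tag{2.1}$$
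*for every finite set $\Gamma$ of vertical bonds.*

**Lemma 2.2.** *Take any coupling of two admissible states, and mark the sites that are minority sites in at least one of them. The probability that a marked path from a given site reaches distance $n\ge0$ is at most $e^{-c\beta(n+1)}$.*

**Proof:** A *contour* is a component of the broken bonds of one column in one configuration, bonds at bounded distance being adjacent. The exterior boundary of a finite connected subset of $\mathbb Z^k$ is connected in this sense [23]. Hence each minority site lies within distance $C|\gamma|$ of some contour $\gamma$.

A marked path therefore yields a chain of distinct contours of total size $N\ge(n+1)/C$, in which consecutive contours are within distance $C(|\gamma|+|\gamma'|)$. There are at most $C^N$ such chains. Half of the bonds of a chain belong to one configuration, so (2.1) applies. □

In particular $E=\{z:\mu(\sigma_{z,0})>0\}$, and admissibility passes to weak limits when the fields and patterns converge.

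**Lemma 2.3.** *Freeze every column outside a finite set $\Lambda\subset\mathbb L$ at a constant value. Then the maximal Gibbs state on $\Lambda\times\mathbb Z^k$ is admissible.*

**Proof:** First replace $\mathbb Z^k$ by an even torus $T$. For $Y\subset\Lambda$, let $\mathcal W$ be the marginal weight of the spins on $Y\times T$, with the vertical bonds of these columns omitted. It is $T$-invariant, and it is log-supermodular by the four functions theorem [2]. Its maximizers are thus closed under maxima, so the largest one is $T$-invariant, that is, constant on each column. (This is the argument that makes periodic minimizers ordered; see [20] and [17, Proposition 3.1].)

Hence the partition function is at least $\max\mathcal W$. The probability of at least $m$ broken vertical bonds in $Y\times T$ is then at most $2^{|Y||T|}e^{-Jm}$.

The measure is reflection positive through planes of sites of $T$. By the chessboard estimate [5, Theorem 5.8], the probability of an intersection of events attached to distinct unit cubes is at most the product of the $|T|$-th roots of the probabilities of their reflected periodic extensions. Attach each bond of $\Gamma$ to the cube based at its lower endpoint. If the bonds of one cube involve a set $Y$ of columns, the extended event has at least $2^{1-k}|Y||T|$ broken bonds. This gives (2.1) on the torus, for any field. (Reflection positivity along flat directions is used for a similar purpose in [1].)

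Add a constant field $h'>0$. For all but countably many $h'$ the Gibbs state on $\Lambda\times\mathbb Z^k$ is unique, and as $h'\downarrow0$ it tends to the maximal state, by the usual monotonicity arguments [14, Chapter 3]. So the maximal state satisfies (2.1). By the Peierls argument, in each column exactly one sign has infinite clusters. This sign is deterministic because the state is ergodic. □

**Lemma 2.4.** *Let $\mu$ be admissible on $\mathbb Z^d$, with pattern $E$.*

*(i) Given $m$, if $\beta$ is large enough, changing $E$ at $m$ or fewer points does not reduce the number of bonds between $E$ and $E^c$. In particular $j_z\le4$.*

*(ii) The site $(z,n)$ is a minority site with probability $w_{j_z}+O(\theta^{2k-1})$. Two distinct sites are both minority sites with probability $O(\theta^{2k-1})$.*

**Proof:** (i) Suppose that flipping $Y$ reduces this number. Take a cube $B\subset\mathbb Z^k$ with $|Y||\partial B|\ll|B|$. With probability at least $1/2$ there is no minority site within distance one of $Y\times B$. On this event, flipping $Y\times B$ multiplies the probability by more than $2$, which is impossible.

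(ii) By Lemma 2.2, outside an event of probability $O(\theta^{2k})$, the minority clusters in $\mathbb Z^d$ of two given sites have bounded diameter. By (i), applied in each copy of $\mathbb L$, a bounded set $A$ is a union of such clusters with probability $O(e^{-J|\partial_vA|})$. Here $\partial_vA$ is the set of vertical bonds leaving $A$, and $|\partial_vA|\ge4k-2$ if $|A|\ge2$. This gives the bound for pairs. A site with no minority neighbour is a minority site with conditional probability $w_{j_z}+O(a^2)$. □

Let $\chi_\xi$ indicate that $\xi$ is a minority site, and write $H$ for entropy. For $\xi=(z,0)$ define
$$\mathcal E_z=\tfrac J2j_z+J\sum_{\xi'\sim\xi}\bar\sigma_\xi\bar\sigma_{\xi'}\,\mu\big(\chi_\xi(1-\chi_{\xi'})\big),\qquad f_z(\mu)=\mathcal E_z-H_\mu(\sigma_\xi\mid\text{past of }\xi),$$
where the past refers to the lexicographic order. Summed over sites, $\mathcal E_z$ gives $J$ times the expected number of broken bonds.

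Any conditional entropy of $\sigma_\xi$ lies between its entropy and its entropy given all other spins. By Lemma 2.4, it is therefore within $O(\varepsilon)$ of the entropy of a Bernoulli$(w_{j_z})$ variable. Hence
$$f_z(\mu)=g(j_z)-w_0+O(\varepsilon).\tag{2.2}$$

**Lemma 2.5.** *Let $\mu,\mu'$ be admissible, and let $Y\subset\mathbb L$ be the set where their patterns or fields differ.*

*(i) They have a coupling in which, for every $(z,n)$, the spins at $(z,n)$ differ with probability at most $e^{-c\beta\operatorname{dist}(z,Y)}$.*

*(ii) Suppose that $\operatorname{dist}(z,Y)>n\ge1$, and that $P,P'\not\ni\xi=(z,0)$ coincide within distance $n$ of $\xi$. Then $H_\mu(\sigma_\xi|\sigma_P)-H_{\mu'}(\sigma_\xi|\sigma_{P'})$ and $\mathcal E_z(\mu)-\mathcal E_z(\mu')$ are $O(\varepsilon e^{-4n})$.*

*(iii) The state $\mu$ is extremal.*

**Proof:** We use cluster swapping [4, 22]. Take independent samples $\sigma,\sigma'$. By the DLR equations, exchanging them on all finite clusters of disagreement that avoid $Y\times\mathbb Z^k$ preserves their joint law. Couple $\sigma$ with the second configuration obtained after the exchange. Lemma 2.2 gives (i).

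Next let $B$ be the ball of radius $n/2$ about $\xi$. Take two samples of $\mu$ that are conditionally independent given their common values on $P\cap B$. Exchange them on the disagreement cluster of $\xi$, if it lies inside $B$. This shows that
$$\mathbb E\big|\mu(\sigma_\xi\mid\sigma_{P\cap B},\sigma_{B^c})-\mu(\sigma_\xi\mid\sigma_{P\cap B})\big|\lesssim e^{-c\beta n}.$$
The same argument with $P=\emptyset$, applied to any local event, shows that the tail field is trivial. This is (iii).

By concavity of entropy, we may replace $P$ and $P'$ by $P\cap B$ with error $O(e^{-c\beta n})$. By (i), the two laws on $B$ are within $O(e^{-c\beta n})$ in total variation. This proves (ii) for $n\ge n_0(d)$. For smaller $n$, use Lemma 2.4. □

Fix $0<\lambda\le a$. Let $\mu^+$ be the plus state in the constant field $\lambda$, and let $\mu^-$ be its spin flip. Both are admissible by Lemma 2.3. Put
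$$\varphi_z(\mu)=f_z(\mu)-g(j_z)-f_z(\mu^+).$$
Then $\varphi_z=O(\varepsilon)$. Moreover, $\varphi_z=O(\varepsilon e^{-4n})$ if, within distance $n$ of $z$, the pattern is constant and $h=\lambda\bar\sigma$.

The next proposition says that patterns nearly minimize $G$.

**Proposition 2.6.** *Let $\mu,\mu_1,\mu_2$ be admissible, with patterns $E,E_1,E_2$ and fields $h,h_1,h_2$. Let $Q_0,Q_1,Q_2$ be disjoint finite sets with union $Q$. Suppose that $E'$ agrees with $E$ on $\overline{Q^c}$ and with $E_i$ on $\bar Q_i$, $i=1,2$. Let $Y_i$ be the union of $Q\setminus Q_i$ and the set where $E\ne E_i$ or $h\ne h_i$. Then*
$$G(E)-G(E')\le\sum_{i=1}^2\sum_{z\in Q_i}\big(\varphi_z(\mu_i)-\varphi_z(\mu)\big)+\sum_{z\in Q}h_z(m_z-m_z')+C\varepsilon\Big(|Q_0|+\sum_{i=1}^2\sum_{z\in\partial Q_i}e^{-\operatorname{dist}(z,Y_i)}\Big).$$
*Here $m_z=\mu(\sigma_{z,0})$, $m'_z=\mu_i(\sigma_{z,0})$ on $Q_i$, and $m'_z=\bar\sigma'_z+O(a)$ on $Q_0$.*

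**Proof:** Let $B$ be a large cube in $\mathbb Z^k$, and put $V_i=Q_i\times B$ and $V=Q\times B$. Couple $\sigma^i\sim\mu_i$ with $\sigma\sim\mu$ as in Lemma 2.5(i). Resample $\sigma^i$ in $V_i$ from its Gibbs kernel, independently for $i=1,2$. On $V_0$ take independent spins that disagree with $E'$ with probability $w_{\min(j_z(E'),4)}$. Let $\sigma'$ consist of these spins on $V$ and of $\sigma$ elsewhere.

Condition on everything that was not resampled and apply the Gibbs variational inequality in $V$. With $\mathcal H$ the Hamiltonian in $V$ for the field $h$, we get
$$\mathbb E\mathcal H(\sigma)-H_\mu(V|V^c)\le\mathbb E\mathcal H(\sigma')-\sum_{i=1}^2H_{\mu_i}(V_i|V_i^c)-H(\sigma'_{V_0}).$$
Divide by $|B|$ and let $B\uparrow\mathbb Z^k$. We compare both sides with sums of the $f_z$.

*Energies.* Only the terms $\mathbb E\chi_\xi\chi_{\xi'}$, for bonds with an end in $V_0$ or leaving some $V_i$, differ from those of the original states. Each is $O(\theta^{2k-1})$. Indeed, given all other variables, a resampled spin with no minority neighbour in its own configuration is a minority site with probability $O(a)$. For a bond leaving $V_i$ far from $Y_i$, the coupling shows that this term is exponentially close to its values under both $\mu$ and $\mu_i$.

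*Entropies.* Expand them by the chain rule. For $z\in Q_i$, subtract from the term of $\mu$ and from the term of $\mu_i$ the respective entropies given the past. By Lemma 2.5(ii), the difference of the two remainders is bounded both by $C\varepsilon e^{-4\operatorname{dist}(z,Q_i^c)}$ and by $C\varepsilon e^{-4\operatorname{dist}(z,Y_i)}$. Summing over $z$ gives the stated error.

Finally, a point of $Q_0$ contributes at most $g(j_z(E'))-w_0+C\varepsilon$ on the right, and (2.2) applies on the left. □

**Corollary 2.7.** *Let $|h|\le\lambda$, and let $Q\subset E$ be finite.*

*(i) $\sum_{z\in Q}\varphi_z(\mu)\ge-C\varepsilon|\partial Q|-Ca\lambda|Q|$.*

*(ii) If $h=-\lambda$ on $Q$, then $G(E)-G(E\setminus Q)\le-\lambda|Q|+C\varepsilon|\partial Q|$.*

**Proof:** For (i), apply Proposition 2.6 to $\mu^+$, with $\mu_1=\mu$, $Q_1=Q\setminus\partial Q$, $Q_0=\partial Q$ and $E'=\mathbb L$. For (ii), apply it to $\mu$, with $\mu_1=\mu^-$, the same $Q_1$, and $Q_0=\bar Q\setminus Q_1$. Then use (i). □

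## 3. APPROXIMATING STATES AND CALIBRATIONS

On $\mathbb L$, the numbers $u,v,x,y$ are non-negative integers with $u+v$ and $x+y$ odd. We call $(p,q)$ *block 1* and $(r,s)$ *block 2*. Let $\mathcal C=\{M\ge M^*\}$, and let $h=\lambda$ on $\mathcal C$ and $h=-\lambda$ elsewhere.

**Proposition 3.1.** *There is an admissible state $\mu_\lambda$ for this field whose pattern $E$ has the following properties.*

*(M1) Membership in $E$ depends only on $(u,v,x,y)$, and is invariant under exchange of the blocks.*

*(M2) Membership in $E$ is preserved when $u,x$ increase and $v,y$ decrease.*

**Proof:** Freeze the columns with $\max(M,M^*)>R$ according to $\mathcal C$, and take the maximal state. Regard frozen spins as having infinite field. The field is then non-decreasing in $u,x$ and non-increasing in $v,y$.

We use the reflection argument of [18]. Condition on the spins on a mirror $p+q=j$, $j\ge1$. The two sides become copies of one ferromagnet with ordered fields. By the FKG inequality, the magnetization does not decrease when $u$ increases by $2$. The other three variables are treated in the same way. A subsequential limit as $R\to\infty$ satisfies (M1), and satisfies (M2) for steps of size $2$.

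It remains to treat the step $(u,v)\to(u+1,v-1)$, from $z$ to $z'$. Suppose that $z\in E$ and $z'\notin E$. By the steps of size $2$, all four block 1 neighbours of $z$ are outside $E$, and all those of $z'$ are in $E$. Since $j_z,j_{z'}\le4$, the block 2 neighbours of $z$ are in $E$ and those of $z'$ are not. So the same situation occurs throughout the $(r,s)$-plane of $z$. Flipping a $2\times2$ square of this plane contradicts Lemma 2.4(i). □

Every lattice step is a sum or difference of steps covered by (M2). Hence $O(\rho^3)$ bonds join $E$ to $E^c$ in a box of side $\rho$ about the origin.

Reflecting $q$ and $s$ and flipping all spins exchanges $M$ and $M^*$. The resulting *dual state* has the same properties, except that its field is $-\lambda$ on $\{M=M^*\}$. This difference plays no role below.

**3.1. Height functions.** The *base point* of $z$ is $\pi=(p+q,r,s)$. The numbers $u,x,y$ are functions of $\pi$. Points over $\pi$ differ by multiples of $\mathbf e=(1,-1,0,0)$, and their values of $p-q$ have the parity of $u+1$. For a function $F(\pi)$ of this parity, write $[F]=\{p-q\le F\}$. The next lemma is a form of L-convexity [21].

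**Lemma 3.2.** *Let $D$ be a finite set of base points. Suppose that $F>Z$ on $D$, and $F\le Z$ at the other points within distance $2$ of $D$. Then*
$$G([F])-G([F-2\cdot 1_D])\ge G([Z+2\cdot1_D])-G([Z]).$$

**Proof:** Write $\Gamma(F)$ for the sum of the terms of $G([F])$ over base points within distance one of $D$. It is submodular, and $\Gamma(F+2)=\Gamma(F)$. For $P\subset P'$, submodularity applied to $X+2\cdot1_P+2\cdot1_{P'}$ and $X+2$ gives
$$\Gamma(X+2\cdot1_P+2\cdot1_{P'})+\Gamma(X)\ge\Gamma(X+2\cdot1_P)+\Gamma(X+2\cdot1_{P'}).$$
So the cost of adding $2\cdot1_D$ does not decrease when we first add $2\cdot 1_P$, for any $P$ comparable with $D$ under inclusion. Up to a constant, $F-2\cdot1_D-Z$ is a sum of such terms near $D$. □

**3.2. Calibrations.** Orient the bonds of $\mathbb L$ along the vectors
$$\tilde e_p=(\operatorname{sgn}q)e_p,\quad\tilde e_q=(\operatorname{sgn}p)e_q,\quad\tilde e_r=(\operatorname{sgn}s)e_r,\quad\tilde e_s=(\operatorname{sgn}r)e_s.$$
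Each axis-parallel line has a constant orientation. A bond is *bad* for a set $A$ if it leads from $A$ to $A^c$. We have
$$\mathcal C=\{\operatorname{sgn}(pq)(|p|+|q|)+\operatorname{sgn}(rs)(|r|+|s|)\ge0\},$$
so $\mathcal C$ has no bad bonds. Its boundary has *flat faces*, such as $\{p=0,\ |q|>|r|+|s|\}$, and *diagonal faces*, contained in $\{|p|+|q|=|r|+|s|\}$.

In each block, the *major* direction is that of the coordinate of larger absolute value, and the other is *minor*. In block 1, a major step preserves $v-u$ and a minor step preserves $u+v$.

Let $\alpha_i=W(5-i)-W(4-i)=(1-\theta)\theta^{k+i-1}$ for $1\le i\le4$. A *weight system* assigns, at each $z$, the numbers $\alpha_1,\dots,\alpha_4$ in some order to the major and minor directions of the two blocks. If the coordinates of a block have equal absolute values, both directions get the average. Write $\omega_z(i)$ for the weight of direction $i$, and put
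$$\operatorname{div}(z)=\sum_i\big(\omega_{z+\tilde e_i}(i)-\omega_{z-\tilde e_i}(i)\big).$$

Suppose that block 1 has constant major and minor weights $\alpha>\alpha'$ near $z$, and that $\max(u,v)\ge4$. Its contribution to $\operatorname{div}(z)$ is then
$$2(\alpha-\alpha')\ \text{ if }v=0,\qquad\alpha-\alpha'\ \text{ if }v=1,\qquad-2(\alpha-\alpha')\ \text{ if }u=0,\qquad-(\alpha-\alpha')\ \text{ if }u=1,\tag{3.1}$$
and zero otherwise. The same holds for block 2. A change of a major weight creates no divergence if it occurs across a surface preserved by the major steps of that block.

Let $I_z$ be the set of directions of the bonds at $z$ that lead from $A^c$ to $A$, and let $n_z$ be the number of bad bonds at $z$. Define the *slack*
$$\operatorname{sl}_z(A)=g(j_z(A))-\sum_{\text{bonds at }z}\big(\tfrac J2-\omega_z(i)\big)\big(1_A(\text{head})-1_A(\text{tail})\big),$$
where $i$ is the direction of the bond.

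**Lemma 3.3.** *We have*
$$CJ\ge\operatorname{sl}_z(A)\ge\tfrac J2n_z+\Big(\sum_{i\in I_z}\omega_z(i)-W(|I_z|)\Big)\ge0.$$
*If $n_z=0$, the slack equals the bracket, so it is $O(a)$. It then vanishes if $I_z$ carries the $|I_z|$ smallest of the $\alpha_i$. For a finite set $L$ disjoint from $A$,*
$$G(A\cup L)-G(A)=\sum_{z\in L}\operatorname{div}(z)+\sum_{z\in\bar L}\big(\operatorname{sl}_z(A\cup L)-\operatorname{sl}_z(A)\big).\tag{3.2}$$

**Proof:** The sum of the $j$ smallest $\alpha_i$ is $W(j)$, and the increments of $W$ are at most $\alpha_1$. This gives the first assertions. Identity (3.2) is summation by parts. The terms containing $J$ cancel, because each point has one incoming and one outgoing bond in each direction. □

## 4. THE ESTIMATE NEAR THE VERTEX

From now on $E$ is the pattern of $\mu_\lambda$ or of its dual. We take $\rho\ge\rho_0$, where $\rho_0=\rho_0(d,\beta)$ is large and **independent of $\lambda$**. Set
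$$\kappa=\theta^{12},\qquad\delta=\theta^{5/4},\qquad\ell=\kappa\rho,\qquad\tau=\theta^{20/3}\rho.$$
We measure how far $E$ protrudes from $\mathcal C$ by the following quantities:
$$U=\{(u,x):(u,v,x,y)\in E\text{ for some }y\text{ and some }v>\max(u,x)\},$$
$$N(\rho)=\#\{(u,x)\in U:\max(u,x)\le\rho\},$$
$$\nu(x)=\#\{y>x:(u,v,x,y)\in E\text{ for some }u\in[x/2,2x]\text{ and }v>u\}.$$
Call $x$ *wide* if $(x,x')\in U$ for at least $x/2$ values $x'\le x$. The sum of the wide $x\le\rho$ is at most $2N(\rho)$. Our induction concerns
$$\Theta(\rho)=N(\rho)+\frac Jb\sum_{\rho/4\le x\le\rho/2,\ x\text{ not wide}}\nu(x).$$

By (M1) and (M2), a point of $E$ with $M<M^*$ forces
$$(u',x')\in U\quad\text{for all }u',x'\in[M,M^*-2]\text{ with }x'\text{ odd}.\tag{4.1}$$

**Lemma 4.1.** *Suppose that $\Theta(\rho)\le\kappa\rho^2$. Then $M^*-M\lesssim\kappa^{1/2}\rho$ on $E\cap\{M\le3\rho/4\}$. Moreover, there are an odd $R\in[\rho/3,\rho/2]$ and an integer $R'\in[R+10,R+C\ell]$ such that:*

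*(a) if $z\in E$ and $[M,M^*]$ contains a point $R+O(\ell)$, then $M^*-M\lesssim\ell$;*

*(b) if $(u,x)\in U$ and $R-5\le\max(u,x)\le R$, then $|u-x|\lesssim\ell$;*

*(c) $(u,x)\notin U$ whenever $R'-5\le u\le R'$ and $x\le R$;*

*(d) $\nu(R)\lesssim b\ell/J$.*

**Proof:** The first claim follows from (4.1). By the weak maximal inequality, all but $\rho/100$ integers $R$ satisfy
$$\#\{(u,x)\in U:M\le\rho,\ |M-R|\le j\}\lesssim\ell j\quad\text{for all }j\ge1.\tag{4.2}$$
Together with (4.1), this gives (a). A pair in $U$ stays in $U$ when its smaller entry is increased by steps of $2$, up to the larger one. This gives (b).

Suppose that every six consecutive values $u\in(R+10,R+j]$ include one with $(u,x)\in U$ for some $x\le R$. For these $u$ we have $(u,x')\in U$ for all odd $x'\in[R,u]$. Then (4.2) gives $j\lesssim\ell$, which proves (c). By (b), such an $R$ is not wide, so Markov's inequality lets us arrange (d). □

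We record one more consequence. If $(u,v,x,y)\in E$ with $x\le R$, $v>u$ and $R/2\le u\le2R$, then (M2) gives
$$y\le R+2\nu(R)+2.\tag{4.3}$$

**Proposition 4.2.** *Suppose that $\Theta(\rho)\le\kappa\rho^2$, or that $\rho$ is large in terms of $\lambda$. Then*
$$M^*\le M+\delta\max(M,\tau)\quad\text{on }E\cap\{M\le3\rho/4\}.\tag{4.4}$$

**Proof:** We use a subcalibration, in the spirit of [10]. In the first case take $R,R'$ from Lemma 4.1, and let
$$\Omega=\big(\{u<v,\ u\le R',\ x\le R\}\cup\{x<y,\ x\le R',\ u\le R\}\big)\setminus\mathcal C.$$
In the second case let $\Omega=\{M^*\le R\}\setminus\mathcal C$, with $R\in[\rho,2\rho]$ chosen below. Put $A=\Omega^c$ and $Q=E\cap\Omega$. Then $|\partial Q|\lesssim\rho^3$. Submodularity and Corollary 2.7(ii) give
$$G(A\cup Q)-G(A)\le G(E)-G(E\setminus Q)\le-\lambda|Q|+C\varepsilon\rho^3.\tag{4.5}$$

Give blocks 1 and 2 the major weights $(\alpha_2,\alpha_1)$ if $x>y$, and $(\alpha_1,\alpha_2)$ otherwise. Give them the minor weights $(\alpha_4,\alpha_3)$ if $v>y$, and $(\alpha_3,\alpha_4)$ otherwise. Let
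$$S=\{(u,v,x):\max(u,x)<v\le R,\ (u,v,x,y)\in E\text{ for some }y\}.$$
In this definition one may take $y\in\{0,1\}$.

*Step 1: the divergence on $Q\cap\{M^*\le R\}$.* We ignore sets of $O(\rho^2)$ points. By (3.1), the divergence then vanishes unless one of $u,v,x,y$ is at most $1$, or $|v-y|\le2$.

Counting signs, each triple of $S$ gives points with $y\le1$ of total divergence $16(\alpha_1-\alpha_3)$. The points with $v\le1$ give the same amount.

Negative terms of order $\alpha_1$ come only from points with $u\le1$ and $x<y$. Each triple $(v,x,y)$ of such points contributes at least $-16\alpha_1$. We count these triples using (M1) and (M2).

- If $v<y$, then $(x,y,v)\in S$. So there are at most $|S|$ such triples.
- If $v>y$, write $\{x,y\}=\{u',x'\}$ with $u'+v$ odd. Then $(u',v,x')$ and $(u',v,x'+1)$ lie in $S$, and different triples give disjoint pairs. So there are at most $|S|/2$ such triples.

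The other negative terms are $O(\alpha_2)$ each, and there are $O(|S|)$ of them. Indeed, a point with $u\le1$ and $y<x$ gives $(u',v,x)\in S$ with $u'\in\{y,y+1\}$. A point with $y\le v\le y+2$ gives $(u,v,x)\in S$. The remaining cases follow by exchanging the blocks. The total divergence is therefore at least
$$\big(32(\alpha_1-\alpha_3)-24\alpha_1-C\alpha_2\big)|S|-Ca\rho^2\ge a|S|-Ca\rho^2.$$

*Step 2: the remaining terms of (3.2).* On a diagonal face of $\mathcal C$, the set $I_z$ contains all four directions. On a flat face it consists of the direction of weight $\alpha_4$. So where $A$ agrees locally with $\mathcal C$, its slack vanishes except at $O(\rho^2)$ points near the edges.

In the second case, the remaining slack is $O\big(J|Q\cap\{M^*>R-5\}|\big)$. The size of $Q$ grows only polynomially in $R$. So for large $\rho$, some $R\in[\rho,2\rho]$ makes this slack at most $\lambda|Q|$.

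In the first case, (a) shows that points of $Q$ with $M^*>R$ have $M,M^*=R+O(\ell)$. Only $O(\ell^2\rho)$ of them satisfy $u\le1$, $x\le1$ or $|v-y|\le2$, so their divergence is at least $-Ca\ell^2\rho-Ca\rho^2$. Up to exchange of the blocks, the boundary of $\Omega$ away from $\mathcal C$ has four parts.

- The part $u=R'$. No point of $Q$ is near it, by (c).
- The part $x=R$, $x>y$. It has no bad bonds. Nearby points of $Q$ have $u,v=R+O(\ell)$, by (a) and (b).
- The wall $x=y$ with $R<x\le R'$ and $v>x$. It has no bad bonds, and nearby points of $Q$ have $x,v=R+O(\ell)$.
- The part $x=R$, $x<y$, $u>R$. By (a) and (4.3), it is near $O(\ell^2(\nu(R)+1))$ points of $Q$.

The second and third parts have total slack $O(a\ell^2\rho)$. By (d), the fourth has slack $O(b\ell^3+J\rho^2)$.

*Step 3.* In both cases (3.2) and (4.5) give
$$|S|\lesssim(\kappa^2+\varepsilon/a)\rho^3+(J/a)\rho^2\lesssim\theta^{24}\rho^3,$$
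because $k\ge26$. By (M2), a point of $E$ with $M\le3R/4$ and $M^*-M=j\ge10$ produces at least $c\min(j,R)^3$ triples in $S$. Hence $j\lesssim\theta^8\rho$, and so $j\le\delta\tau$. For $3R/4<M\le3\rho/4$, which occurs only in the first case, use the first claim of Lemma 4.1. □

## 5. THE ESTIMATE ON THE FIRST LAYER

The error in (4.5) is too large to detect a displacement of a face by one layer. We now remove a single layer, and use translation invariance to reduce the error to order $\rho^2$.

Assume (4.4). We work in the half-space $p>q$, where $v=p-q$ and $E=[F]$ for a height function $F$, by (M2). The bound on the number of boundary bonds lets us fix an integer $t\in[\tau,2\tau]$ for which $\{F>t\}$ has $O(\rho^3/t)$ boundary points in $\{u,x,y\le\rho\}$.

Let $R_0\le R_1\le R_2\le3\rho/5$ be integers with $R_1\ge\rho/3$ and $R_1-R_0\lesssim\ell$. For $x\le R_1$ and $u\le R_2$, put
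$$\zeta=\begin{cases}\max(u,t),&x<y,\\ \max\big(u,\ t,\ x,\ u+2(x-R_0)\big),&x>y.\end{cases}$$
Elsewhere put $\zeta=10\rho$. The boundary of the region $\{x\le R_1,\ u\le R_2\}$ is the *cut*. The four expressions define the *flat face*, the *plateau*, the *diagonal face* and the *ramp*.

Let $Z$ be the largest number of the correct parity not exceeding $\zeta$. Put
$$A=[Z],\qquad D=\{F>Z\}\cap\{x\le R_1,\ u\le R_2\},\qquad L=[Z+2\cdot1_D]\setminus A.$$
Let $E'$ be $E$ with the top point over each $\pi\in D$ removed. All removed points lie outside $\mathcal C$. Let $n$ be the number of points of $D$ with $x\ge R_1-5$ or $u\ge R_2-5$.

**Proposition 5.1.** *Under these assumptions,*
$$b\,\Theta(\rho/4)+\lambda|D|\le\frac b{64}\big(N(\rho)+\kappa\rho^2\big)+CJn.$$

We need two lemmas. Call a base point *exceptional* if it is within distance $10$ of the cut, of the boundary of a face, or of one of the sets $u=0$, $x=0$, $y=0$, $x=y$.

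A non-exceptional point has *type 2* if the ball of radius $5$ about it lies in $D$. It has *type 1* if this ball lies in the diagonal face and meets $D$ exactly where $Z=x-1$. Let $\mathcal I$ be the set of points within distance $5$ of $D$ that have neither type.

By (M2), $F$ decreases by at most $1$ when $u$ increases by $1$. This has two consequences on the diagonal face. First, if $D$ contains a point with $Z=x$, it contains the next point in the $u$-direction. Second, $E=\{v\le x+1\}$ over the ball of radius $4$ about a point of type 1.

**Lemma 5.2.** $G(E)-G(E')\le-\lambda|D|+C\varepsilon(|\mathcal I|+\rho^3/t)$.

**Proof:** Apply Proposition 2.6 with $\mu_1,\mu_2$ the laws of $(\sigma_{z+e_p})$ and $(\sigma_{z+\mathbf e})$. Write $\varrho(\pi)=\operatorname{dist}(\pi,\mathcal I)$, and let $v_0\in[t/3,2t/3]$ be even. Define the three sets as follows.

- $Q_0$ consists of the points within distance one of a removed point over which $\varrho\le1$.
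- $Q_1$ consists of the other points over base points of type 1 with $|v-x|\le3+\varrho/10$.
- $Q_2$ consists of the other points over base points of type 2 with $v_0\le v\le2\rho$.

The hypotheses on $E'$ hold, and $|Q_0|\lesssim|\mathcal I|$. The sums of $\varphi_z(\mu_i)-\varphi_z(\mu)$ telescope along $e_p$ and $\mathbf e$.

Over $\pi$ there are $O(1)$ points of $\partial Q_1$. Within distance $c\varrho(\pi)-C$ of them, the pattern is constant, $h=\lambda\bar\sigma$, and there is no point of $Y_1$. So the telescoped sum and the error term of $Q_1$ are both $O(\varepsilon|\mathcal I|)$.

Over any base point, $Y_2$ has $O(1)$ points outside $Q_1$. Over a point of type 1, $Q_1$ has $O(1+\varrho)$ points, at distance at least $\varrho$ from $Q_2$. So the sides of $Q_2$ give an error $O(\varepsilon|\mathcal I|)$.

By (4.4), the top of $Q_2$ is at distance $c\rho$ from $E$ and from $\{h=\lambda\}$, and its contribution is negligible. For the bottom we average over $v_0$. The averaged error term is $O(\varepsilon(|\mathcal I|+\rho^3/t))$. The bottom layers fill a slab contained in $E$, with $O(|D|+t|\mathcal I|)$ boundary points. By Corollary 2.7(i), the average of $-\sum_{\rm bottom}\varphi_z$ is at most $C\varepsilon(|\mathcal I|+\rho^3/t)+Ca\lambda|D|$.

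Finally, write $m_z=\bar\sigma_z+O(a)$ and sum the remainders by parts. The field term equals $-2\lambda|D|+O(a\lambda(|D|+|\mathcal I|))$. □

We now choose the weights. Put $\ell'=2(R_1-R_0)+20$.

- If $v\le t+3$, the major and minor weights are $(\alpha_3,\alpha_4)$ in block 1 and $(\alpha_1,\alpha_2)$ in block 2.
- If $v>t+3$, the minor weights are $\alpha_4$ in block 1 and $\alpha_3$ in block 2. The major weight $\alpha_1$ goes to block 2 if
$$0<x-y\le2(v-u)\qquad\text{and}\qquad\big(x\le R_0-5\ \text{ or }\ v-u\ge\ell'\big),$$
and to block 1 otherwise. The other major weight is $\alpha_2$.

Let $X=\sum_{z\in\bar L}\operatorname{sl}_z(A\cup L)$.

**Lemma 5.3.** $|\mathcal I|\lesssim\rho^3/t+X/\alpha_3$.

**Proof:** There are $O(\rho^2)$ relevant exceptional points, and the plateau is covered by the choice of $t$. Over each of the other faces, the points $v=Z+2$ lie in one lattice hyperplane, or in two for the diagonal face. In each orthant these hyperplanes are spanned by vectors of the forms $\tilde e_i$ and $\tilde e_i-\tilde e_j$. A non-exceptional point of $\mathcal I$ lies at bounded distance from a place where $1_L$ changes along one of these vectors.

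On a line in direction $\tilde e_i$, every second change is a bad bond. For the other directions, suppose that $z+\tilde e_i\in L$, $z+\tilde e_j\notin A\cup L$ and $\omega_z(i)>\omega_z(j)$. Then either $z$ has a bad bond, or $i\in I_z$ and $j\notin I_z$. In both cases $\operatorname{sl}_z(A\cup L)\ge\alpha_3/2$. The order of the weights changes $O(1)$ times along a line. So, with $O(1)$ exceptions, every second change on the line costs this much slack. There are $O(\rho^2)$ lines. □

**Proof of Proposition 5.1:** Write $N=N(\rho)$, and let $\eta>0$ be a small constant depending only on $d$. We bound (3.2) from below. Sets of $O(\rho)$ points contribute $O(J\rho)$ and are ignored. The slack of $A$ near the cut is $O(Jn)$, and $A$ has no bad bonds elsewhere near $L$.

We use the following consequence of (M1) and (M2):
$$\text{if }\pi\in D\text{ has }u\le t+5\text{ and }y>x\ge10t,\text{ then }x\text{ is wide.}\tag{5.1}$$

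*Step 1: points of $L$ with $v\le t+5$.* In the interior of the plateau, $I_z$ is empty or consists of the two directions of block 1. So $A$ has no slack there. The divergence is non-negative unless $u\le1$ or $x\le1$.

Consider the points with $u\le1$ or $x\le1$, and those near the edges where the plateau meets the flat or the diagonal face. By (4.4), $O(t^2)$ of them have $x\le10t$. The others have $O(1)$ values of $u$, a wide $x$, and $x<y\le(1+\delta)x$. So there are $O(t^2+\delta N)$ such points, each costing $O(a)$.

Along the wall $x=y$, the slack is $O(\alpha_2)$ for each pair $(u,x)$ that occurs. Splitting at $x=t/\eta$ and using (5.1), there are $O(t^2/\eta+\eta N)$ such pairs.

*Step 2: the slack of $A$ near points of $L$ with $v>t+5$.* Where $x>y$ and $v>u$, the set $A$ is $\{\gamma\le0\}$, with
$$\gamma=\min\big(v,\ R_0+(v-u+1)/2\big)-x.$$
Each oriented step lowers $\gamma$ by one, except the major step of block 1 on the ramp, which preserves it. Hence $I_z$ is one of the following:

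- empty;
- the minor direction of block 1;
- all four directions;
- all directions except the major one of block 1.

The last case occurs only if $x\ge R_0$ and $v-u<\ell'$, where the omitted direction has weight $\alpha_1$. So the slack vanishes in every case, also along the edges between faces. It vanishes on the flat face in $\{x<y\}$ as well.

Only the vertical wall of $A$ along $x=y$, $x>u$ remains. Its points have slack $O(\alpha_3)$. A point of nonzero slack lies in $\bar L$ only next to points of $L$ with $y>x>u$, and for these $(x,u)\in U$ by (M1). The total is $O(\alpha_3N)$.

*Step 3: the divergence at points of $L$ with $v>t+5$.* Major steps preserve $v-u$ and $x-y$. So, apart from the terms (3.1), the only divergence comes from the change of weights at $x=R_0-5$. This affects $O(\ell'^2+\rho)$ points and costs $O(a\ell^2)$, apart from an ignored set.

*Points with $y\le1$.* Their divergence is at least $cb$. On the diagonal face with $u\le x/2-C$, it is at least $ca$. Every pair $(u,x)\in U$ with $t+5<M\le\rho/4$ and $x\ge4$ gives such a point.

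*Points with $u\le1$.* They lie on the diagonal face and have divergence at least $-2\alpha_2$. For a given $x$ there are $O(x)$ of them. If there is one, (M2) provides at least $x/5$ points with the same $x$, with $y\le1$, and with divergence at least $ca$. Half of that gain absorbs the loss.

*Points with $x\le1$.* They also have divergence at least $-2\alpha_2$. By (M2), $O(\eta N)$ of them satisfy $y\le\eta u$. Let $y_*$ be the largest $y$ among the others. Their number is $O(y_*^2/\eta)$.

Suppose that $y_*\ge20t$, and consider pairs $(x,y)$ with $1\le x\le y_*/8$ and $y_*/2\le y\le y_*$. By (M2), the corresponding line of base points in the $u$-direction meets $D$. By (4.4), it does not meet $D$ for $u\le t+5$. So it contains a step from $u+1$ to $u$ that leaves $D$, and this step is a bad bond of $A\cup L$. Therefore $X\ge cJy_*^2$. In all cases, the points with $x\le1$ cost at most
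$$Cb\big(\eta N+t^2/\eta+X/(\eta J)\big).$$

*Step 4: conclusion.* Let $x\in[\rho/16,\rho/8]$ be not wide. For each $y$ counted by $\nu(x)$, the line in the $u$-direction meets $D$. By (5.1), it does not meet $D$ for $u\le t+5$. Thus it too contains a bad bond, and
$$X\ge\frac J2\sum_{\rho/16\le x\le\rho/8,\ x\text{ not wide}}\nu(x).$$

By Lemma 3.2, $G(A\cup L)-G(A)\le G(E)-G(E')$. Insert Lemmas 5.2 and 5.3, identity (3.2) and the bounds above. Since $\varepsilon\ll\alpha_3$, we obtain
$$cb\,\Theta(\rho/4)+\lambda|D|\le C\Big[(\eta b+\delta a+\alpha_3)N+(a+b/\eta)t^2+a\ell^2+\varepsilon\rho^3/t+J\rho+Jn\Big].$$
Here $\delta a=\theta^{1/4}b$ and $\alpha_3\le\theta b$. Moreover,
$$at^2\lesssim\theta^{1/3}b\kappa\rho^2,\qquad a\ell^2=\theta^{11}b\kappa\rho^2,\qquad\varepsilon\rho^3/t\le\theta^{k-65/3}b\kappa\rho^2.$$
Choose $\eta$ small, then $\beta$ large, then $\rho_0$ large. □

## 6. THE SADDLE-SHAPED STATE

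**Theorem 6.1.** *For every $d\ge30$ there is $\beta_0(d)$ with the following property. For $\beta\ge\beta_0(d)$ there are $r_0<\infty$ and an extremal Gibbs state $\mu$ of the zero-field Ising model on $\mathbb L\times\mathbb Z^{d-4}$, invariant under $\mathbb Z^{d-4}$, such that*
$$\mu(\sigma_{z,n})\ge1-Ce^{-4\beta(d-4)}\quad\text{if }M(z)>(1+e^{-20\beta})M^*(z)+r_0,$$
$$\mu(\sigma_{z,n})\le-1+Ce^{-4\beta(d-4)}\quad\text{if }M^*(z)>(1+e^{-20\beta})M(z)+r_0.$$
*No translate of $\mu$ by a vector outside $\{0\}\times\mathbb Z^{d-4}$ is stochastically comparable with $\mu$.*

**Proof:** Fix $\lambda\in(0,a]$. We claim that
$$\Theta(\rho)\le\kappa\rho^2\quad\text{for all }\rho\ge\rho_0.\tag{6.1}$$

*Large scales.* If $\rho$ is large in terms of $\lambda$, then (4.4) holds. Apply Proposition 5.1 with $R_0=R_1=R_2=R\in[\rho/3,\rho/2]$. The sets $D=D_R$ increase with $R$ and have size $O(\rho^3)$, and $n=|D_R|-|D_{R-6}|$. So some $R$ satisfies $CJn\le\lambda|D|$, since otherwise $|D_R|$ would grow exponentially. Thus
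$$\Theta(\rho/4)\le\big(N(\rho)+\kappa\rho^2\big)/64.$$
As $N(\rho)\le(\rho+1)^2$, the number $\limsup_{\rho\to\infty}\Theta(\rho)/\rho^2$ is finite. The last inequality shows that it is at most $\kappa/3$. So (6.1) holds for all large $\rho$.

*Passing from $\rho$ to $\rho/4$.* Suppose that $\Theta(\rho)\le\kappa\rho^2$ and $\rho\ge\rho_0$. Then (4.4) holds by Proposition 4.2. Take $R,R'$ from Lemma 4.1, and apply Proposition 5.1 with
$$R_1=R,\qquad R_2=R',\qquad R_0=R-\lceil C_1\ell\rceil,$$
where $C_1=C_1(d)$ is large. We estimate $n$.

By (c), no point of $D$ has $u\ge R'-5$. Consider a point of $D$ with $x\ge R-5$. If $x>y$, then (a) and (b) give $u,F=R+O(\ell)$. The ramp lies above $F$ when $C_1$ is large, so there is no such point. If $x<y$, then either $u\ge x$ or $(x,u)\in U$. Hence $u=R+O(\ell)$ by (b), and (4.3) gives $n\lesssim\ell(\nu(R)+1)$.

By (d), $Jn\lesssim b\ell^2+J\ell$. Proposition 5.1 now gives $\Theta(\rho/4)\le\kappa(\rho/4)^2$. This proves (6.1).

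*Removing the field.* By (6.1) and Lemma 4.1, every $z\in E$ satisfies $M^*-M\lesssim\theta^6(M+\rho_0)$. Hence
$$M^*\le(1+\theta^5)M+r_0\quad\text{on }E,$$
with $r_0$ independent of $\lambda$. Applied to the dual state, the same argument gives $M\le(1+\theta^5)M^*+r_0$ on $E^c$.

Let $\lambda\downarrow0$ along a sequence for which the states and their patterns converge. The limit $\mu$ is an admissible Gibbs state at zero field. Its pattern $E$ satisfies both inequalities and (M1). It is extremal by Lemma 2.5(iii), and Lemma 2.4(ii) gives the bounds on the magnetization.

*Translates.* Suppose that $\mu$ is comparable with a translate by a vector whose $\mathbb Z^4$-component $\mathbf k$ is nonzero. Then $E$ and $E+\mathbf k$ are nested. Since $E=-E$, it follows that $E=E+\mathbf k$.

Write $\mathbf k=\mathbf k^++\mathbf k^-$ with $M^*(\mathbf k^+)=M(\mathbf k^-)=0$. Suppose that both parts are nonzero. For large $m$, a lattice point near $-m\mathbf k^+$ lies in $E$, while its translate by $m\mathbf k$ is near $m\mathbf k^-$ and lies in $E^c$. If one part vanishes, every line parallel to $\mathbf k$ eventually lies in the same one of $E$ and $E^c$, although both sets are non-empty. Either case contradicts $E=E+\mathbf k$. □

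**Remark 6.2.** *Both $E$ and $E^c$ are symmetric under $z\mapsto-z$, and each contains all distant lattice points of an open cone. So no half-space approximates either phase on large scales.*
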